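\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}
\usepackage[linesnumbered,ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Fume}{\mbox{FuMe}}
\newcommand{\RFume}{\mbox{R-FuMe}}

\title{Fast Shortest $k$-Link Monge Paths via\\ Functional Merging of Penalised Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Optimal univariate $k$-means, monotone segmentation and length-limited Huffman coding all
reduce to finding a shortest path with exactly $k$ links in a graph whose weights satisfy
the Monge condition. Linear time suffices if each link is charged a known penalty, but the
penalty that produces $k$ links has to be found. Aggarwal, Schieber and Tokuyama (1994) asked
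whether the problem can be solved in $O(n\,\mathrm{polylog}\,n)$ operations on $n$ vertices,
whatever the size of the weights. We show that it can. Our algorithm, Functional Merging
(\Fume{}), treats the optimal cost of each block of vertices as a function of the penalty,
and keeps a single piece of this function as the blocks are merged. It is deterministic and
takes $O(n\log k)$ time and $O(n)$ memory. A randomised version, which is also exact, takes
$O(n\log\log k)$ expected time. It follows that univariate $k$-means has complexity
$\Theta(n\log n)$, and that an optimal prefix code with codewords of length at most $L$ can
be built from $n$ sorted frequencies in $O(n\log L)$ time.
\end{abstract}

\noindent\textbf{Keywords:} Changepoints; Convex minorant; Dynamic programming; $k$-means;
Monge property; Parametric search.

\section{Introduction}

Dividing an ordered set into a prescribed number of consecutive groups is a basic task in
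statistics and computer science. It arises in scalar quantisation \citep{wu}; clustering on
the line \citep{gronlund}; estimating changepoints in a monotone mean \citep{hardwick,gao};
building prefix codes of bounded length \citep{lh,lp}; and finding extremal polygons
\citep{boyce}. In each case a division into $k$ groups is a path with $k$ links through the
vertices $0,\dots,n$, and the weights of the links satisfy the Monge condition.

The difficulty lies in prescribing $k$. If we instead charge a penalty $\lambda$ per link,
a best path can be found in $O(n)$ time \citep{wilber}. Every $k$ is optimal for some
penalty, so it is enough to find a suitable $\lambda$. For integer weights of size at most
$U$ one can use bisection, at a cost of $O(n\log U)$ \citep{bein,ast}. This cost grows with
the precision of the data, and it gives no bound for real weights.

Methods whose operation count does not depend on the weights have been much slower.
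Dynamic programming with matrix searching costs $O(nk)$ \citep{smawk}. Using the parametric
search of \citet{megiddo}, \citet{ast} reduced this to $O(n\sqrt{k\log n}+n\log n)$, and
asked whether $O(n\,\mathrm{polylog}\,n)$ is possible. \citet{schieber} obtained
$n2^{O(\sqrt{\log k\log\log n})}$ for $k=\Omega(\log n)$, which to our knowledge is still the
best bound for general $k$. \citet{wan} records the question as open, and answers it when
$k$ or $n-k$ is polylogarithmic in $n$. Here we answer it for all $k$. With
$m=\min\{k,n-k+1\}$, we give a deterministic algorithm that takes $O(n\log 2m)$ time, and a
randomised one that takes $O(n\log\log 4m)$ expected time. Logarithms are to base 2.

Our approach has a parallel in the FOCuS algorithm of \citet{focus} for online changepoint detection.
That work faces a similar obstacle: a recursion is cheap for one value of a parameter, the
post-change mean, but the right value is unknown. FOCuS regards the solution as a function of
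the parameter. The pieces of this function are vertices of a convex minorant, and new data
alter them through a number of local moves that is constant on average. We take a similar view
of the penalty. The penalised cost of any block of vertices is a piecewise linear function
of $\lambda$, whose pieces again lie on a convex minorant. We show that joining two blocks
shifts the optimal piece by at most one position. We can therefore begin with many short
blocks, for which the right penalty is easy to find, and repair the penalty with one local
move per block each time the blocks are merged in pairs.

Several of our tools are known. Convexity in $k$ and the path exchange argument are in
\citet{ast}. That optimal solutions with $j$ and $j+1$ links interlace goes back to
\citet{boyce}, and \citet{smawk} used it to add a link in linear time. Following the pieces
of a penalised cost over a range of penalties is the idea of \citet{crops}. Sharing a budget
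greedily between convex costs is the marginal analysis of \citet{fox}, and refining such an
allocation in stages recalls \citet{fj} and \citet{hochbaum}. Our sampling step is modelled
on \citet{floyd}. What is new is the use of independent blocks of equal length, at a sequence
of scales, to locate the penalty, together with the resulting bounds.

Section~\ref{sec:det} sets up the problem, describes \Fume{} and bounds its cost.
Section~\ref{sec:rand} speeds it up by sampling. Section~\ref{sec:ext} gives two extensions,
and Section~\ref{sec:app} applies the results to clustering, changepoints and coding. We end
with a discussion of what remains open. Proofs omitted from the main text are in the
appendices.

\section{Deterministic search for the penalty}\label{sec:det}

\subsection{Problem Set-up and Background}

Each pair of integers $0\le u<v\le n$ is a \emph{link}, with a real weight $w(u,v)$. We
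assume the Monge condition
\begin{equation}\label{eq:monge}
w(u,v)+w(u',v')\le w(u,v')+w(u',v)\qquad\text{for all } u<u'<v<v'.
\end{equation}
As in the earlier work, it takes unit time to evaluate a weight, or to add, subtract or
compare two numbers.

A \emph{block} is an interval of vertices $I=[a,c]$, with length $|I|=c-a\ge1$. A $j$-link
path in $I$ is a sequence $P=(p_0,\dots,p_j)$ with $a=p_0<\dots<p_j=c$, and its weight is
$w(P)=\sum_{i=1}^j w(p_{i-1},p_i)$. Let $f_I(j)$ be the least weight of such a path, and call
a $j$-link path \emph{shortest} if it has this weight. Given $1\le k\le n$, we want a
shortest $k$-link path in $[0,n]$. We omit the subscript $I$ when $I=[0,n]$.
Table~\ref{tab:bounds} lists the running times for this problem.

\begin{table}[t]
\centering
\begin{tabular}{ll}
\toprule
Method & Time\\
\midrule
Bisection, for integer weights of size at most $U$ & $O(n\log U)$\\
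\citet{smawk} & $O(nk)$\\
\citet{ast} & $O(n\sqrt{k\log n}+n\log n)$\\
\citet{schieber}, for $k=\Omega(\log n)$ & $n2^{O(\sqrt{\log k\log\log n})}$\\
\citet{wan} & $O(\sqrt{nk(n-k)\log n\log(n-k)})$\\
\midrule
\Fume{} (Theorem~\ref{thm:det}) & $O(n\log 2m)$\\
\RFume{} (Theorem~\ref{thm:rand}), in expectation & $O(n\log\log 4m)$\\
\bottomrule
\end{tabular}
\caption{Cost of finding a shortest $k$-link path, where $m=\min\{k,n-k+1\}$.}
\label{tab:bounds}
\end{table}

We use two published algorithms as subroutines.
\begin{enumerate}
\item[(A1)] The row minima of an $r\times s$ Monge matrix, whose entries can each be
evaluated in constant time, can be found in $O(r+s)$ time \citep{smawk}.
\item[(A2)] Under \eqref{eq:monge}, a path of least weight in a block $I$, with no
restriction on its number of links, can be found with $O(|I|)$ evaluations, additions and
comparisons \citep{wilber,ls}.
\end{enumerate}

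\subsection{\Fume{}: following the penalised cost over $\lambda$}

For a block $I$, define the penalised cost as a function of the penalty,
\[
Q_I(\lambda)=\min_{1\le j\le |I|}\{f_I(j)+\lambda j\}.
\]
A path in $I$ is \emph{$\lambda$-optimal} if its weight plus $\lambda$ times its number of
links equals $Q_I(\lambda)$. Such a path is shortest for its own number of links. Define the
\emph{gains}
\[
g_I(j)=f_I(j)-f_I(j+1),\qquad 1\le j<|I|,
\]
with the conventions $g_I(0)=+\infty$ and $g_I(|I|)=-\infty$. Counting over $1\le j<|I|$, let
\begin{equation}\label{eq:K}
K^-_I(\lambda)=1+\#\{j:g_I(j)>\lambda\},\qquad
K^+_I(\lambda)=1+\#\{j:g_I(j)\ge\lambda\}.
\end{equation}
Both counts are non-increasing in $\lambda$. We also allow $\lambda=+\infty$, for which the
optimal path is the one with a single link, and $\lambda=-\infty$, for which it is the one
with $|I|$ links. These cases agree with all sufficiently large, or sufficiently negative,
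finite penalties.

The next result, which is essentially that of \citet{ast}, says that every point
$(j,f_I(j))$ lies on the convex minorant of these points, and that the gains are the
breakpoints of $Q_I$.

\begin{proposition}\label{prop:hull}
The gains $g_I(j)$ are non-increasing in $j$. A shortest $j$-link path in $I$ is
$\lambda$-optimal if and only if
\begin{equation}\label{eq:opt}
g_I(j)\le\lambda\le g_I(j-1),
\end{equation}
or equivalently $K^-_I(\lambda)\le j\le K^+_I(\lambda)$. Given $\lambda$, we can compute
$K^-_I(\lambda)$, $K^+_I(\lambda)$ and a $\lambda$-optimal path with any chosen number of
links in this range in $O(|I|)$ time.
\end{proposition}

See Appendix~\ref{app:prop} for a proof. We define the \emph{error} of a penalty $\lambda$ as
the distance from $k$ to the interval $[K^-(\lambda),K^+(\lambda)]$. Our task is to find a
penalty with error zero.

We cannot afford to compute all the pieces of $Q$. Instead, for an integer $b\le n$, let
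$\mathcal B_b$ consist of the $b$ blocks with endpoints $\lfloor in/b\rfloor$,
$i=0,\dots,b$. Their lengths lie between $1$ and $\lceil n/b\rceil$, and each block of
$\mathcal B_b$ is the union of two blocks of $\mathcal B_{2b}$. We replace $Q$ by
$\sum_{B\in\mathcal B_b}Q_B$, the penalised cost of paths that are forced through these
endpoints. The breakpoints of this sum are the gains of all the blocks, pooled together. Of
each $Q_B$ we keep only the current piece and one neighbour.

Algorithm~\ref{alg:fume} finds a penalty that gives $k$ links for this sum, halves $b$, and
repeats. We consider its two steps in turn.

\begin{algorithm}[t]
\caption{\Fume{}}\label{alg:fume}
\KwIn{the number of links $k$; a starting penalty $\lambda\in[-\infty,+\infty]$.}
$D\gets$ the error of $\lambda$\;
\lIf{$D\ge k$}{$\lambda\gets+\infty$ and $D\gets k-1$}
$b_0\gets$ the largest power of two that is at most $D+1$\;
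\For{$b=b_0,\ b_0/2,\ \dots,\ 1$}{
  choose $j_B\in[K_B^-(\lambda),K_B^+(\lambda)]$ for $B\in\mathcal B_b$, with $\sum_B j_B$
  nearest to $k$\tcp*{Step 1}
  compute a $\lambda$-optimal $j_B$-link path in each $B$\;
  \While(\tcp*[f]{Step 2}){$\sum_B j_B\ne k$}{
    \eIf{$\sum_B j_B<k$}{
      take the $B$ with largest $g_B(j_B)$, and set $\lambda\gets g_B(j_B)$,
      $j_B\gets j_B+1$\;
    }{
      take the $B$ with smallest $g_B(j_B-1)$, and set $\lambda\gets g_B(j_B-1)$,
      $j_B\gets j_B-1$\;
    }
    replace the path in $B$ by a shortest $j_B$-link path\;
  }
}
\Return{the path in $[0,n]$, and $\lambda$.}
\end{algorithm}

\subsubsection{Step 1: Merging the blocks}

By Proposition~\ref{prop:hull}, Step 1 costs $O(n)$ over all blocks. The $j_B$ are chosen by
starting from $K_B^-(\lambda)$ and raising them greedily. What matters is how far their sum
can be from $k$. For FOCuS, the candidates for a concatenation of two series are among the
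candidates for the two parts. The following result plays the corresponding role here.

\begin{proposition}\label{prop:merge}
If a block $I$ is cut into consecutive blocks $B_1,\dots,B_b$, then for every $\lambda$ and
for either choice of sign,
\[
\Big|K^\pm_I(\lambda)-\sum_{i=1}^b K^\pm_{B_i}(\lambda)\Big|\le b-1 .
\]
\end{proposition}

The proof is in Appendix~\ref{app:lemmas}. Merging can move the count in either direction.
For example, let $w(u,v)=(v-u)^2$ and cut $[0,6]$ at the vertex 3. The whole block has three
links at both $\lambda=5$ and $\lambda=3$. The two halves have two links in total at
$\lambda=5$, and four at $\lambda=3$.

\subsubsection{Step 2: Moving along the convex minorant}

We call one pass through the while loop a \emph{move}. A move takes $\lambda$ to the next
breakpoint of $\sum_B Q_B$, and it changes the path in only one block.

\begin{proposition}\label{prop:move}
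Given a shortest $j$-link path in $I$, we can compute in $O(|I|)$ time a shortest
$(j+1)$-link path if $j<|I|$, and a shortest $(j-1)$-link path if $j>1$. In particular we can
compute $g_I(j)$ and $g_I(j-1)$ in this time.
\end{proposition}

This is the known interlacing argument, which we include in Appendix~\ref{app:lemmas}. At the
start of Step 2 we apply it once to every block, and place the relevant gains in a heap.
After a move we apply it again to the block that changed. Hence Step 2 costs
\begin{equation}\label{eq:step2}
O\big(n+e\,(n/b+\log 2b)\big)
\end{equation}
if it makes $e$ moves. It is important here that the blocks have nearly equal lengths. All
the moves may fall in the same block, but each still costs only $O(n/b)$ apart from the heap.
As $b$ halves, moves become twice as expensive and half as many are needed.

\begin{theorem}\label{thm:det}
For any weights satisfying \eqref{eq:monge}, and any starting penalty with error $D$,
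\Fume{} returns a shortest $k$-link path in $O(n\log(D+2))$ time and $O(n)$ memory. Starting
from the better of $\lambda=+\infty$ and $\lambda=-\infty$, the time is $O(n\log 2m)$, where
$m=\min\{k,n-k+1\}$.
\end{theorem}

\begin{proof}
Line 2 can only reduce $D$. After it we have $D\le k-1$, and so $b\le k\le n$ throughout.

We claim that \eqref{eq:opt} holds for every block $B$, with $j=j_B$, throughout Step 2. It
holds at the start by the choice in Step 1. Suppose that $\sum_Bj_B<k$. As $k\le n$, some
block has $j_B<|B|$, so the largest gain $g_B(j_B)$ is finite. By \eqref{eq:opt}, setting
$\lambda$ to this gain does not increase $\lambda$, so all the upper inequalities remain true.
All the lower ones hold because the gain was the largest. In the chosen block we now have
$g_B(j_B+1)\le\lambda=g_B(j_B)$, which is \eqref{eq:opt} for $j_B+1$. The case
$\sum_Bj_B>k$ is symmetric, where $k\ge b$ ensures that some block has $j_B>1$. This proves
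the claim. Each move brings the sum one closer to $k$, so Step 2 ends with
\begin{equation}\label{eq:balanced}
\sum_{B\in\mathcal B_b}K_B^-(\lambda)\le k\le\sum_{B\in\mathcal B_b}K_B^+(\lambda).
\end{equation}
When $b=1$ it ends with a $\lambda$-optimal $k$-link path in $[0,n]$, as required.

The number of moves is the distance from $k$ to
$[\sum_BK_B^-(\lambda),\sum_BK_B^+(\lambda)]$ at the start of the iteration. For $b=b_0$,
Proposition~\ref{prop:merge} bounds this by $D+b_0-1<3b_0$. For smaller $b$, we know that
\eqref{eq:balanced} holds for $\mathcal B_{2b}$. Each of the $b$ merges changes either sum by
at most one, so there are at most $b$ moves. By \eqref{eq:step2} an iteration costs
$O(n+b\log 2b)$, and summing over $b$ gives $O(n\log 2b_0)=O(n\log(D+2))$.

We store the heap and a constant number of paths per block, which takes $O(n)$ memory.
Finally, the penalties $+\infty$ and $-\infty$ have errors $k-1$ and $n-k$, the smaller of
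which is $m-1$.
\end{proof}

Every penalty computed by \Fume{} is a difference of two path weights. The numbers therefore
do not grow from one iteration to the next, and the algorithm is strongly polynomial.

\section{Randomised search for the penalty}\label{sec:rand}

\Fume{} spends $O(n)$ time to halve its bound on the error. We now show that in the same time
we can reduce an error of $D$ to $O(D^{3/4})$. With $D^{3/4}$ blocks,
Proposition~\ref{prop:merge} says that the pooled gains locate the penalty to this accuracy.
There are too many of them to visit one at a time. However, Theorem~\ref{thm:det} lets us
compute any single gain by working only within its own block, so we can sample them.

Assume that $1<k<n$, as otherwise there is only one path. A \emph{bracket} is a pair of
penalties $(\alpha,\beta)$, possibly infinite, with
\[
K^+(\beta)<k<K^-(\alpha).
\]
This implies $\alpha<\beta$. The \emph{width} of the bracket is $K^-(\alpha)-K^+(\beta)$.

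To \emph{test} a penalty $\lambda$ we compute $K^-(\lambda)$ and $K^+(\lambda)$. If $k$ lies
between them, Proposition~\ref{prop:hull} gives a shortest $k$-link path and we stop.
Otherwise we replace $\beta$ by $\min\{\beta,\lambda\}$ if $K^+(\lambda)<k$, and $\alpha$ by
$\max\{\alpha,\lambda\}$ if $K^-(\lambda)>k$. A test costs $O(n)$ and never increases the
width.

\begin{algorithm}[t]
\caption{\RFume{} (one round)}\label{alg:round}
\KwIn{a bracket $(\alpha,\beta)$ of width $D$.}
$h\gets\lceil D^{3/4}\rceil$ and $r\gets k-K^+(\beta)$\;
compute $K_B^+(\beta)$ and $K_B^-(\alpha)$ for each $B\in\mathcal B_h$\;
let $\mathcal G=\{(B,j):B\in\mathcal B_h,\ K_B^+(\beta)\le j<K_B^-(\alpha)\}$ and
$T=\#\mathcal G$\;
draw $s=\lceil (T/h)^2\rceil$ pairs from $\mathcal G$, independently and uniformly\;
for each sampled $(B,j)$, run \Fume{} in $B$ with $j$ links, starting from $\beta$, and
compute $g_B(j)$\;
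\For{each $\rho\in\{r-7h,\ r+7h\}$ with $1\le\rho\le T$}{
  test the $\lceil\rho s/T\rceil$th largest sampled gain\;
}
\Return{the updated bracket.}
\end{algorithm}

Our randomised algorithm, \RFume{}, first finds a bracket of width at most $3m^2$, as
described in Lemma~\ref{lem:start}. It repeats Algorithm~\ref{alg:round} while the width
exceeds an absolute constant $D_0$. It then runs \Fume{} starting from $\beta$.

\begin{theorem}\label{thm:rand}
For any weights satisfying \eqref{eq:monge}, \RFume{} returns a shortest $k$-link path. It
uses $O(n)$ memory and $O(n\log\log 4m)$ expected time, where $m=\min\{k,n-k+1\}$.
\end{theorem}

Appendix~\ref{app:rand} contains the proof. The expectation is over the draws made by the
algorithm, and nothing is assumed about how the weights were generated. The draws affect the
running time but not the optimality of the answer.

\section{Extensions of \Fume{}}\label{sec:ext}

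Some applications ask for the best path with \emph{at most} $k$ links. By
Proposition~\ref{prop:hull}, $f(j)$ decreases up to $j=K^-(0)$, where it attains its minimum.
It is therefore enough to solve the problem with exactly $\min\{k,K^-(0)\}$ links. For
$k\ge2$ this takes $O(n\log k)$ time, or $O(n\log\log 4k)$ expected time.

In model selection one often needs several values $k_1<\dots<k_q$. The penalty returned for
$k_{i-1}$ has error at most $k_i-k_{i-1}$ for $k_i$, so we use it as the starting penalty.
Take $k_0=0$, and start from $+\infty$ for $k_1$. By Theorem~\ref{thm:det} and concavity of
the logarithm, the total time is
\[
O\Big(n\sum_{i=1}^q\log(k_i-k_{i-1}+2)\Big)=O\big(nq\log(2+k_q/q)\big).
\]

\section{Application of \Fume{} to clustering, changepoints and coding}\label{sec:app}

The reductions in this section are known, and we recall them so that the new bounds can be
checked. We assume $k\ge2$ and $L\ge2$, and now also allow multiplication and division. Each
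factor $\log k$ or $\log L$ becomes $\log\log 4k$ or $\log\log 4L$, in expectation, if we use
\RFume{}.

We begin with clustering, for which \citet{gronlund} review the earlier bounds.

\begin{corollary}\label{cor:kmeans}
An optimal $k$-means or $k$-medians clustering of $n$ sorted real numbers can be found in
$O(n\log k)$ time. For unsorted numbers, with $k$ part of the input, both problems have
complexity $\Theta(n\log n)$ in the algebraic computation tree model.
\end{corollary}

\begin{proof}
Let $x_1\le\dots\le x_n$. Assigning each point to its nearest centre shows that the clusters
can be taken to be intervals. So we set
\[
w(u,v)=\min_\mu\sum_{i=u+1}^v|x_i-\mu|^p ,
\]
with $p=2$ or $p=1$. Cumulative sums give each weight in constant time.

To check \eqref{eq:monge}, let $\mu$ be an optimal centre for $(u,v']$, and let
$\mu'\in[x_{u'+1},x_v]$ be one for $(u',v]$. If $\mu\le\mu'$, use $\mu$ for $(u,v]$ and $\mu'$
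for $(u',v']$. Compared with the right-hand side of \eqref{eq:monge}, this only moves the
points $x_{v+1},\dots,x_{v'}$ from $\mu$ to $\mu'$, which is at least as close to them. The
case $\mu>\mu'$ is symmetric. Theorem~\ref{thm:det} now gives the upper bounds.

When $k=n-1$, the optimal cost is zero exactly when two of the numbers are equal. Deciding
this needs $\Omega(n\log n)$ operations \citep{benor}.
\end{proof}

Next we consider changepoints in a mean that can only increase. This is the reduced isotonic
regression problem of \citet{hardwick} and \citet{gao}.

\begin{corollary}
For any real $x_1,\dots,x_n$, a non-decreasing least squares fit with at most $k$ distinct
values can be found in $O(n\log k)$ time.
\end{corollary}

\begin{proof}
Let $z$ be the isotonic regression of $x$. Its entries are the slopes of the convex minorant
of the cumulative sums, so it can be found in $O(n)$ time. As $z$ is the projection of $x$
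onto a convex set, every non-decreasing $\theta$ satisfies
\[
\|x-\theta\|^2\ge\|x-z\|^2+\|z-\theta\|^2 .
\]
Equality holds if $\theta$ is constant on each level set of $z$, because the residuals $x-z$
sum to zero there. Solve the $k$-means problem for the sorted vector $z$, and let $\theta_i$
be the centre nearest to $z_i$, with ties going to the smaller centre. This $\theta$ is
non-decreasing, minimises the right-hand side, and gives equality.
\end{proof}

Lastly we consider length-limited Huffman coding. The package-merge algorithm of \citet{lh}
takes $O(nL)$ time, and \citet{schieber} obtained $n2^{O(\sqrt{\log L\log\log n})}$ using the
reduction of \citet{lp}; see also \citet{golin}.

\begin{corollary}
Given frequencies $0<q_1\le\dots\le q_n$ and a limit $L$ with $\log n\le L<n$, the codeword
lengths $\ell_t\le L$ of a binary prefix code minimising $\sum_tq_t\ell_t$ can be found in
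$O(n\log L)$ time.
\end{corollary}

\begin{proof}
Let $S_t=q_1+\dots+q_t$ for $t\le n$, and $S_t=S_n+(LS_n+1)(t-n)$ for $t>n$. This sequence is
convex, so the weights $w(u,v)=S_{2v-u}$ on the vertices $0,\dots,n-1$ satisfy
\eqref{eq:monge}. For a path $(p_0,\dots,p_j)$ write $n_i=2p_i-p_{i-1}$.

Take an optimal code tree, of height $j\le L$. It is a full binary tree, and we may assume
that smaller frequencies are no nearer the root than larger ones. Let $p_i$ be the number of
its internal nodes at depth at least $j-i$. Then $0=p_0<\dots<p_j=n-1$, and $n_i$ is the
number of leaves at depth at least $j-i+1$. Hence the cost of the code is the weight of this
path, and it is at most $LS_n$.

Conversely, take a best path with $j\le L$ links, found as in Section~\ref{sec:ext}. Its
weight is at most $LS_n$, so every $n_i\le n$. Put $\ell_t=\#\{i:n_i\ge t\}\le L$, which makes
$\sum_tq_t\ell_t$ equal to the weight of the path. With $n_{(1)}\ge\dots\ge n_{(j)}$ the sorted
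values, the rearrangement inequality and a telescoping sum give
\[
\sum_{t=1}^n2^{-\ell_t}=n-\sum_{i=1}^j2^{-i}n_{(i)}
\le n-\sum_{i=1}^j2^{-(j-i+1)}n_i=n-p_j=1 .
\]
By Kraft's inequality these are the lengths of a prefix code, which is therefore optimal.
\end{proof}

\section{Discussion}

Theorem~\ref{thm:det} settles the question of \citet{ast}, but we have not determined the
exact complexity of the $k$-link problem. For $1<k<n$ there is a lower bound of $\Omega(n)$,
since with weights of the form $w(u,v)=c_v$ the problem is to select the $k-1$ smallest of
$c_1,\dots,c_{n-1}$. We do not know whether the remaining factor of $\log\log 4m$ can be
removed, nor whether a deterministic algorithm can match \RFume{}.

Our results concern worst-case operation counts, and we report no timings. The constants in
\Fume{} are those of a few calls to (A1) and (A2) per iteration. Those in \RFume{}, and $D_0$
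in particular, are large, as they were chosen to keep the proof short.

The Monge condition is used in all three propositions. It fails for least squares
segmentation of an arbitrary series without a monotonicity constraint, so our bounds do not
cover that problem. Also, FOCuS maintains the whole of its function, whereas we visit only
the pieces of $Q$ that we need. Repeated use of Proposition~\ref{prop:move} gives all of
$f(1),\dots,f(n)$ in $O(n^2)$ time, and it would be interesting to know how far this can be
reduced.

\newpage
\appendix
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

\section{Proof of Proposition \ref{prop:hull}}\label{app:prop}

\paragraph{An exchange inequality}
Write $\wedge$ for minimum and $\vee$ for maximum. Any two links $(u,v)$ and $(u',v')$ satisfy
\begin{equation}\label{eq:sub}
w(u\wedge u',v\wedge v')+w(u\vee u',v\vee v')\le w(u,v)+w(u',v').
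\end{equation}
If one link lies strictly inside the other, this is \eqref{eq:monge}. Otherwise the two sides
contain the same links. The next lemma extends \eqref{eq:sub} to paths.

\begin{lemma}\label{lem:exchange}
Let $P=(p_0,\dots,p_j)$ and $P'=(p'_0,\dots,p'_{j'})$ be paths, possibly in different blocks.
Suppose that $0\le t\le j'-j$, that $p_0\le p'_t$ and that $p'_{t+j}\le p_j$. Define
\begin{align*}
R&=(p'_0,\dots,p'_{t-1},\ p_0\vee p'_t,\dots,p_j\vee p'_{t+j}),\\
S&=(p_0\wedge p'_t,\dots,p_j\wedge p'_{t+j},\ p'_{t+j+1},\dots,p'_{j'}).
\end{align*}
Then $R$ is a path from $p'_0$ to $p_j$ with $j+t$ links, $S$ is a path from $p_0$ to
$p'_{j'}$ with $j'-t$ links, and $w(R)+w(S)\le w(P)+w(P')$.
\end{lemma}

\begin{proof}
The termwise maximum and minimum of two strictly increasing sequences are strictly
increasing. The assumptions give $p_0\vee p'_t=p'_t$ and $p_j\wedge p'_{t+j}=p'_{t+j}$. So $R$
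and $S$ are paths with the stated endpoints, $R$ begins with the first $t$ links of $P'$, and
$S$ ends with the last $j'-t-j$ links of $P'$. For the remaining links, apply \eqref{eq:sub}
to $(p_{i-1},p_i)$ and $(p'_{t+i-1},p'_{t+i})$, and sum over $i=1,\dots,j$.
\end{proof}

We call this operation \emph{exchanging $(P,P')$ with shift $t$}. If the two paths are in the
same block, every shift $0\le t\le j'-j$ is allowed.

\begin{proof}[Proof of Proposition \ref{prop:hull}]
Exchanging shortest paths with $j$ and $j+2$ links, with shift 1, gives
$2f_I(j+1)\le f_I(j)+f_I(j+2)$. So the gains are non-increasing. The increments of
$f_I(j)+\lambda j$ are $\lambda-g_I(j)$, and thus its minimisers are the $j$ that satisfy
\eqref{eq:opt}. By \eqref{eq:K} these form the interval $[K_I^-(\lambda),K_I^+(\lambda)]$.

The computation is trivial for infinite $\lambda$. Otherwise, note that adding a constant to
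all weights preserves \eqref{eq:monge}. Run (A2) with the weights $w+\lambda+\varepsilon$,
and again with $w+\lambda-\varepsilon$. Here $\varepsilon>0$ is an arbitrarily small symbolic
quantity, which we implement by comparing pairs lexicographically. This gives
$\lambda$-optimal paths $P$ and $P'$ with $K_I^-(\lambda)$ and $K_I^+(\lambda)$ links. For $j$
between these values, exchange $(P,P')$ with shift $j-K_I^-(\lambda)$. The total number of
links is unchanged and the total weight does not increase. Both new paths are therefore
$\lambda$-optimal, and $R$ has $j$ links.
\end{proof}

\section{Merging and interlacing Lemmas}\label{app:lemmas}

\subsection{The effect of merging two blocks}

We first show that extending a block cannot reduce its number of links.

\begin{lemma}\label{lem:mono}
If the blocks $I\subseteq J$ share an endpoint, then $K_I^-(\lambda)\le K_J^-(\lambda)$ for
all finite $\lambda$.
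\end{lemma}

\begin{proof}
Let $P$ be $\lambda$-optimal in $J$ with $j=K_J^-(\lambda)$ links, and let $P'$ be
$\lambda$-optimal in $I$ with $j'=K_I^-(\lambda)$ links. Suppose that $j<j'$.

If the blocks share their left endpoint, exchange $(P,P')$ with shift $j'-j$. This is allowed
since $p_0=p'_0$ and $p'_{j'}\le p_j$. Then $S$ is a $j$-link path in $I$, and $R$ is a
$j'$-link path in $J$. If they share their right endpoint, use shift 0. This is allowed since
$p_0\le p'_0$ and $p'_j\le p'_{j'}=p_j$. Then $R$ is a $j$-link path in $I$, and $S$ is a
$j'$-link path in $J$.

In either case the penalised costs of the new paths sum to at most
$Q_I(\lambda)+Q_J(\lambda)$, so both are $\lambda$-optimal. But then $I$ has a
$\lambda$-optimal path with fewer than $K^-_I(\lambda)$ links, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:merge}]
By induction it is enough to take $b=2$, with $I=[a,c]$ cut at the vertex $z$. Infinite
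penalties agree with suitable finite ones, and $K^+(\lambda)=K^-(\lambda-\varepsilon)$ in all
three blocks for small enough $\varepsilon>0$. So we need only treat $K^-$ at a finite
$\lambda$, which we drop from the notation. We set $K^-_{[u,u]}=0$.

Take a $\lambda$-optimal path in $I$ with $K_I^-$ links, and one of its links $(u,v)$ with
$u\le z\le v$. Suppose that the path has $i$ links before $u$ and $i'$ links after $v$, so
$K_I^-=i+i'+1$. Each subpath is $\lambda$-optimal between its own endpoints, and has the
fewest links among such paths, as otherwise we could replace it. Lemma~\ref{lem:mono}
therefore gives
\[
i=K^-_{[a,u]}\le K^-_{[a,z]}\le K^-_{[a,v]}=i+1,\qquad
i'=K^-_{[v,c]}\le K^-_{[z,c]}\le K^-_{[u,c]}=i'+1 .
\]
Adding these shows that $K^-_{[a,z]}+K^-_{[z,c]}$ is within one of $K_I^-$.
\end{proof}

\subsection{Adding or removing one link}

\begin{lemma}\label{lem:interlace}
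Let $P=(p_0,\dots,p_j)$ be a shortest $j$-link path in $I$. If $j<|I|$, some shortest
$(j+1)$-link path has its $i$th vertex in $[p_{i-1},p_i]$ for all $1\le i\le j$. If $j>1$,
some shortest $(j-1)$-link path has its $i$th vertex in $[p_i,p_{i+1}]$ for all
$1\le i\le j-2$.
\end{lemma}

\begin{proof}
Exchanging two shortest paths whose numbers of links differ by one gives two paths with the
same pair of link counts, and with no greater total weight. So both new paths are shortest.

Let $P'$ be a shortest $(j+1)$-link path. Exchanging $(P,P')$ with shift 0 gives a shortest
$(j+1)$-link path $S$ with $s_i\le p_i$ for $i\le j$. Exchanging $(P,S)$ with shift 1 then
gives a shortest $(j+1)$-link path whose $i$th vertex is $p_{i-1}\vee s_i\in[p_{i-1},p_i]$.

Let $P''$ be a shortest $(j-1)$-link path. Exchanging $(P'',P)$ with shift 0 gives a shortest
$(j-1)$-link path $R$ with $r_i\ge p_i$. Exchanging $(R,P)$ with shift 1 then gives a shortest
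$(j-1)$-link path whose $i$th vertex is $r_i\wedge p_{i+1}\in[p_i,p_{i+1}]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:move}]
Let $I=[a,c]$. Lemma~\ref{lem:interlace} confines the vertices of the new path to windows
$W_0=\{a\},W_1,\dots,W_{j\pm1}=\{c\}$. These satisfy $\max W_{i-1}\le\min W_i$, and their
total size is $O(|I|)$. Set $E_0(a)=0$, and for $v\in W_i$ compute
\[
E_i(v)=\min\{E_{i-1}(u)+w(u,v):u\in W_{i-1},\ u<v\},
\]
discarding any $v$ for which there is no such $u$. We treat $v=\min W_i$ by a direct scan.
Every other $v\in W_i$ exceeds all $u\in W_{i-1}$, so for these $v$ the values being minimised
form a full Monge matrix, and (A1) applies. Stage $i$ thus costs $O(\#W_{i-1}+\#W_i)$. The
total cost is $O(|I|)$, and we recover the path by backtracking from $c$.
\end{proof}

\section{On the expected running time of \RFume{}}\label{app:rand}

\subsection{Main result}

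\paragraph{Overview of the proof}
Theorem~\ref{thm:rand} follows from three lemmas, which are proved in
Appendix~\ref{app:randlemmas}.
\begin{enumerate}
\item Lemma~\ref{lem:start}: we can find a bracket of width at most $3m^2$ in $O(n)$ time.
\item Lemma~\ref{lem:cost}: a round takes $O(n)$ time.
\item Lemma~\ref{lem:shrink}: with probability at least $7/8$, a round either stops or
reduces the width from $D$ to at most $26\lceil D^{3/4}\rceil$.
\end{enumerate}
We fix $D_0$ so that $26\lceil D^{3/4}\rceil\le D^{4/5}$ for all $D>D_0$.

\begin{proof}[Proof of Theorem \ref{thm:rand}]
The output comes either from a test or from \Fume{}, so it is always a shortest $k$-link
path. Call a round successful if it stops, or if it reduces the width from $D$ to at most
$D^{4/5}$. The width starts at no more than $3m^2$ and never increases, so there are
$O(\log\log4m)$ successful rounds. Whatever has happened before, a round is successful with
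probability at least $7/8$. Hence the expected number of rounds is $O(\log\log 4m)$, and each
uses $O(n)$ time and memory. At the end $\beta$ has error less than $D_0$, so the final call
to \Fume{} takes $O(n)$ time.
\end{proof}

\subsection{Bracketing and sampling Lemmas}\label{app:randlemmas}

\begin{lemma}\label{lem:start}
If $1<k<n$, then in $O(n)$ time we can either solve the problem or find a bracket of width at
most $3m^2$.
\end{lemma}

\begin{proof}
The bracket $(-\infty,+\infty)$ has width $n-1$, which is enough if $m^2\ge n$. Otherwise
$2\le m<\sqrt n$, and so $3m\le n+1$. We run Steps 1 and 2 of \Fume{} once, on
$\mathcal B_m$, with $k$ replaced by a target $k'\in[m,n]$. By \eqref{eq:balanced} and
Proposition~\ref{prop:merge}, the resulting penalty satisfies
\[
K^-(\lambda)\le k'+m-1,\qquad K^+(\lambda)\ge k'-m+1 .
\]

If $m=k$, start from $+\infty$ and take $k'=2k$. Then $K^+(\lambda)>k$ and
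$K^-(\lambda)<3m$. Testing $\lambda$ either stops or sets $\alpha=\lambda$, which gives a
width below $3m$.

If $m=n-k+1$, start from $-\infty$ and take $k'=k-m$. Then $K^-(\lambda)<k$ and
$K^+(\lambda)>n-3m$. Testing $\lambda$ either stops or sets $\beta=\lambda$, which again gives
a width below $3m$.

In both cases there are at most $2m$ moves. By \eqref{eq:step2} they cost
$O(n+m\log m)=O(n)$.
\end{proof}

For the remaining lemmas, consider a round that starts from a bracket $(\alpha,\beta)$ of
width $D>D_0$. All quantities refer to this starting bracket. Note that $h\le D\le n$. By
\eqref{eq:K}, the set $\mathcal G$ consists of exactly those pairs $(B,j)$ with
$\alpha<g_B(j)<\beta$. Applying Proposition~\ref{prop:merge} at both $\alpha$ and $\beta$
gives
\begin{equation}\label{eq:T}
|T-D|\le 2h .
\end{equation}
By our choice of $D_0$, it follows that $D/2\le T\le 2D$ and $s=O(D^{1/2})$.

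\begin{lemma}\label{lem:cost}
A round takes $O(n)$ time.
\end{lemma}

\begin{proof}
Line 2 and the tests take $O(n)$ time by Proposition~\ref{prop:hull}. We draw a pair by
drawing an integer in $[1,T]$ and searching the cumulative sums of
$K_B^-(\alpha)-K_B^+(\beta)$. Drawing the sample and sorting its gains thus cost
$O(h+s\log D)=O(n)$.

For a sampled pair $(B,j)$, the penalty $\beta$ has error $j-K_B^+(\beta)<T$ for the $j$-link
problem in $B$. So Theorem~\ref{thm:det} and Proposition~\ref{prop:move} give $g_B(j)$ in
$O((n/h)\log D)$ time. Over the whole sample this is $O(nD^{-1/4}\log D)=O(n)$.
\end{proof}

\begin{lemma}\label{lem:shrink}
With probability at least $7/8$, a round either stops or returns a bracket of width at most
$26h$.
\end{lemma}

\begin{proof}
List the gains of the pairs in $\mathcal G$ as $\gamma_1\ge\dots\ge\gamma_T$, breaking ties in
any fixed way. Fewer than $i$ of them exceed $\gamma_i$, and at least $i$ of them are greater
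than or equal to it. Therefore
\[
\sum_BK_B^-(\gamma_i)\le\sum_BK_B^+(\beta)+i\le\sum_BK_B^+(\gamma_i).
\]
We apply Proposition~\ref{prop:merge} to each sum, and use $K^+(\beta)=k-r$, to obtain
\begin{equation}\label{eq:rank}
K^-(\gamma_i)\le k+(i-r)+2h,\qquad K^+(\gamma_i)\ge k+(i-r)-2h .
\end{equation}

Next we locate the gain that is tested for a given $\rho\in[1,T]$. The positions of the
sampled pairs in the list can be written as $\lceil TU_1\rceil,\dots,\lceil TU_s\rceil$, where
the $U$'s are independent and uniform on $(0,1)$. Let $t=\lceil\rho s/T\rceil$. The tested
gain is $\gamma_i$ with $i=\lceil TU_{(t)}\rceil$, where $U_{(t)}$ is the $t$th smallest of
the $U$'s. This has a Beta distribution with mean $t/(s+1)$, which is within $1/s$ of
$\rho/T$, and with variance at most $1/(4s)$. By Chebyshev's inequality, with probability at
least $15/16$,
\begin{equation}\label{eq:close}
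|i-\rho|\le\frac{2T}{\sqrt s}+\frac Ts+1\le 4h ,
\end{equation}
where we used $T/\sqrt s\le h$. With probability at least $7/8$, \eqref{eq:close} holds for
each of the at most two values of $\rho$ that are used. Suppose that it does, and that neither
test stops the algorithm. Let $(\alpha',\beta')$ be the returned bracket.

Consider $\rho=r-7h$. By \eqref{eq:T} we have $r<D\le T+2h$, so $\rho\le T$. If $\rho<1$, then
already $K^+(\beta)=k-r\ge k-7h$. Otherwise $r-11h\le i\le r-3h$, and \eqref{eq:rank} gives
$K^-(\gamma_i)<k$ and $K^+(\gamma_i)\ge k-13h$. As the test did not stop, it ensured that
$\beta'\le\gamma_i$. In both cases $K^+(\beta')\ge k-13h$.

Consider $\rho=r+7h$, which is at least 1. If $\rho>T$, then already
$K^-(\alpha)-k=D-r\le T+2h-r<9h$. Otherwise $r+3h\le i\le r+11h$, and \eqref{eq:rank} gives
$K^+(\gamma_i)>k$ and $K^-(\gamma_i)\le k+13h$. As the test did not stop, it ensured that
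$\alpha'\ge\gamma_i$. In both cases $K^-(\alpha')\le k+13h$.

Subtracting the two bounds shows that the new width is at most $26h$.
\end{proof}

\end{document}
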